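\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\PS}{\mathcal P}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\mathrm{SL}}

\title{Growth gaps of algebraic sets in word metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated Zariski dense subgroup of an almost simple algebraic group over a number field, equipped with an arbitrary word metric. We prove that proper subvarieties of bounded degree fill a uniformly exponentially small part of the balls of $\Gamma$ if and only if the rational parabolic subgroups satisfy a moment condition of Dal'bo-Otal-Peign\'e type. The condition is empty for anisotropic groups. The conclusion therefore holds for every finite generating set of every irreducible cocompact lattice of higher rank. For simply connected, absolutely almost simple groups we deduce a Hilbert irreducibility theorem for word balls, with an exponential error term. The main tool is a convergence theorem for the Poincar\'e series of reductive subgroups.
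\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}\label{Section1}

Let $k\subset\mathbb C$ be a number field, and let $\bG\subset \SL_N$ be a nontrivial connected semisimple $k$-group whose proper normal $k$-subgroups are finite. Consider a finitely generated Zariski dense subgroup $\Gamma$ of $\bG(k)$, with the word length $|\cdot|$ of a finite symmetric generating set $S$. These assumptions are kept throughout. We study the algebraic properties of an element drawn uniformly from a large ball of the Cayley graph.

Write $A(n)=\{g\in\Gamma:|g|=n\}$ and $\delta=\lim\frac1n\log\sharp A(n)$. The Tits alternative gives $\delta>0$, and submultiplicativity gives $\sharp A(n)\ge e^{\delta n}$. The \textit{weights} and the \textit{Poincar\'e series} of a set $X\subset\bG(\mathbb C)$ are
$$
w_n(X)=e^{-\delta n}\,\sharp(X\cap A(n)),\qquad \PS_X(s)=\sum_{g\in X\cap\Gamma}e^{-s|g|}.
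$$

\begin{defn}[Growth gap]
A set, or a family of sets, has a \textit{growth gap} if there are $C,\epsilon>0$ such that $w_n(X)\le Ce^{-\epsilon n}$ for all $n$ and all members $X$ of the family.
\end{defn}

A set with a growth gap fills an exponentially small proportion of spheres and balls, and its complement is called \textit{exponentially generic}. The problem considered here is the following.

\begin{quest}
Do the proper subvarieties of $\bG$, and the thin sets of Hilbert's irreducibility theorem, have a growth gap for every choice of $S$?
\end{quest}

Two other ways of sampling $\Gamma$ are well understood. Random walks were treated by Rivin \cite{Riv}, Jouve-Kowalski-Zywina \cite{JKZ}, Lubotzky-Meiri \cite{LM} and Aoun \cite{Aoun}. Balls for a matrix norm in an arithmetic lattice were treated by Gorodnik-Nevo \cite{GN}. Word balls are harder, because the uniform measure on a ball is not a convolution power; see the discussion of combinatorial balls in \cite{Kow}. Bourgain-Gamburd-Sarnak \cite{BGS} sieve in word balls of free groups.

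Genericity theorems that hold for arbitrary word metrics have relied on negative curvature. They concern hyperbolic groups \cite{GTT}, groups with a contracting element \cite{YangGen}, and acylindrically hyperbolic groups. In the last class, Choi \cite{Choi} proved that Morse elements are generic, and Ding-Yang \cite{DY} recently obtained an exponential rate. Irreducible lattices of higher rank are not acylindrically hyperbolic, so these theorems do not apply to them. We answer the Question for anisotropic groups, which cover the cocompact lattices of every higher rank.

\begin{rem}
Simplicity cannot be dropped. The product of free groups $F_2\times F_3$ is Zariski dense in $\SL_2\times \SL_2$, and $\{1\}\times F_3$ has positive density in the balls of the standard generating set.
\end{rem}

\subsection{Convergence of Poincar\'e series}
Our starting point is Yang's study of cusp-uniform actions \cite{Yang}. Following Dal'bo-Otal-Peign\'e \cite{DOP}, he shows that the Poincar\'e series of a peripheral subgroup converges at the critical exponent of the whole group. His partial shadow lemma uses this convergence to discard the geodesics which linger near such subgroups. The growth of the whole group is then characterized by a moment condition on the parabolic subgroups.

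We carry this scheme to word metrics on linear groups, with algebraic subgroups in place of peripheral ones. The first step needs no hypothesis on $\Gamma$, and applies for instance to $\SL_d(\mathbb Z)$.

\begin{thm}\label{ThmConv}
There is an integer $r\ge1$ such that, for every $S$, the following hold.
\begin{enumerate}
\item There is $C>0$ with $1\le w_n(\Gamma)\le C(n+1)^r$ for all $n$.
\item $\PS_{\mathbf M}(\delta)<\infty$ for every proper reductive $k$-subgroup $\mathbf M$ of $\bG$.
\end{enumerate}
\end{thm}

The first assertion is a direct use of Quint's generic products \cite{Quint}. The new point is the second, and its uniform version in Proposition \ref{Convergence}. In higher rank a subgroup may have no domain of discontinuity in the flag variety, so the argument of \cite{DOP} is not available. We use the weights of a representation to detect the point where a path leaves the subgroup.

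\subsection{Characterizing the growth gap of subvarieties}
The subgroups not covered by Theorem \ref{ThmConv} lie in parabolic $k$-subgroups. A \textit{parabolic coset} is a set $\bP x$, where $\bP$ is a proper parabolic $k$-subgroup and $x\in\Gamma$.

\begin{defn}
The pair $(\Gamma,S)$ satisfies the \textit{parabolic moment condition} if for every $t>0$ there is $C_t$ such that
\begin{equation}\label{Moment}
\sum_{g\in\Gamma\cap\bP x}|g|^t e^{-\delta|g|}\le C_t
\end{equation}
for all parabolic cosets $\bP x$.
\end{defn}

Here is the main result.

\begin{thm}\label{mainthm}
For any finite symmetric generating set $S$, the conditions below are equivalent.
\begin{enumerate}
\item $(\Gamma,S)$ satisfies the parabolic moment condition.
\item The family of parabolic cosets has a growth gap.
\item For each $D$, the family of proper closed subvarieties of $\bG(\mathbb C)$ of degree at most $D$ has a growth gap.
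\end{enumerate}
In particular, if $\bG$ is anisotropic over $k$, then $(3)$ holds for every $S$.
\end{thm}

\begin{rem}
The substance is ``$(1)\Rightarrow(3)$''. A convergent series only says that the weights of a subgroup are small on average. We show that all varieties of polynomially large weight are accounted for by reductive subgroups of small height. Their union then has weight at most $1/2$ at some scale, and this bound can be iterated along a geodesic.
\end{rem}

A subset of $\bG(k)$ is \textit{thin} \cite{Serre} if it is covered by finitely many proper subvarieties and finitely many sets $\pi(Y(k))$. Here $Y$ is an absolutely irreducible $k$-variety, and $\pi:Y\to\bG$ is dominant and generically finite of degree at least $2$.

\begin{thm}[Hilbert irreducibility in word balls]\label{ThmThin}
Suppose that $\bG$ is absolutely almost simple and simply connected, and that the conditions of Theorem \ref{mainthm} hold. Then every thin subset of $\bG(k)$ has a growth gap.
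\end{thm}

Simple connectedness is needed, since the image of a nontrivial isogeny is thin and may contain $\Gamma$. The next two statements are unconditional.

\begin{cor}\label{CorLattice}
Let $\Gamma<H$ be one of the following:
\begin{itemize}
\item an irreducible cocompact lattice in a connected semisimple Lie group $H$ of real rank at least two, with trivial center and no compact factors;
\item a finitely generated dense subgroup of $H=\mathrm{SO}(3)$ or $H=\mathrm{SU}(d)$, $d\ge2$, with algebraic entries.
\end{itemize}
Then for every finite symmetric generating set of $\Gamma$:
\begin{enumerate}
\item every proper real algebraic subset of $H$ has a growth gap;
\item regular semisimple elements are exponentially generic;
\item two independent uniform elements of the ball of radius $n$ generate a Zariski dense subgroup with probability $1-O(e^{-\epsilon n})$, for some $\epsilon>0$.
\end{enumerate}
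\end{cor}

\begin{cor}\label{CorGalois}
Let $\mathcal A$ be a central division algebra of degree $d\ge2$ over $k$, and $\Gamma$ a finitely generated Zariski dense subgroup of $\SL_1(\mathcal A)$. In every word metric, the elements whose reduced characteristic polynomial has Galois group $\mathfrak S_d$ over $k$ are exponentially generic.
\end{cor}

Corollary \ref{CorGalois} applies to cocompact lattices in $\SL_d(\mathbb R)$ for every $d$. We do not prove the parabolic moment condition for non-uniform lattices. For $\SL_d(\mathbb Z)$, our theorems reduce the Question to counting the elements that carry one rational subspace to another.

\subsection{Organization of paper}
Section \ref{Section2} collects facts on degrees, heights and decompositions of $\bG$. Section \ref{Section3} proves Theorem \ref{ThmConv}. Section \ref{Section4} shows that the weights of subvarieties decay faster than any power, and Section \ref{Section5} turns this into an exponential estimate for the action on lines. Section \ref{Section6} contains the sieve. The main theorem and the corollaries are proved in Section \ref{Section7}.

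\section{Preliminaries}\label{Section2}

\subsection{Notations and Conventions}
\begin{enumerate}
\item We write $a\prec b$ for $a\le Cb$. The positive constants $C,c$ may change from line to line. They may depend on $\bG,\Gamma,S$ and on any representation, degree bound or exponent that has been fixed. They never depend on the group elements, lines or varieties considered. \textit{Bounded} means lying in a compact set with the same dependence.

\item We fix a geodesic word for each element of $\Gamma$. To \textit{cut} $g$ is to write it as a product of consecutive subwords. Cutting into three pieces gives
\begin{equation}\label{Cut}
w_{l+m+n}(X)\le e^{-\delta(l+n)}\sum_{x\in A(l)}\sum_{z\in A(n)}w_m(x^{-1}Xz^{-1}).
\end{equation}

\item A \textit{variety} is a Zariski closed subset of $\bG(\mathbb C)\subset\mathbb C^{N^2}$. Its degree is the sum of the degrees of its irreducible components, and is invariant under left and right translations. We have $\deg(V\cap V')\le\deg V\deg V'$, and an irreducible variety of degree at most $D$ is the zero set of polynomials of degree at most $D$ \cite{Heintz}.

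\item We fix a finite extension $k'\subset\mathbb C$ of $k$ over which $\bG$ splits. Representations are rational and defined over $k'$. A \textit{line} is a one-dimensional subspace over $k'$. For a place $v$ of $k'$, the norm $\|\cdot\|_v$ of a vector or matrix is the largest absolute value of its coordinates.
\end{enumerate}

\subsection{Heights}
The \textit{height} of a line $k'y$ is $\sum_v[k'_v:\mathbb Q_v]\log\|y\|_v$. The height of a subspace is that of its top exterior power, and the height of a number $a$ is that of $k'(1,a)$. We use the following standard facts, valid in bounded dimension and for $R\ge1$; see \cite{BoGu}.

\begin{itemize}
\item[(H1)] There are at most $e^{CR}$ lines of height at most $R$. In a fixed representation, the entries of $g\in A(n)$ have height $\prec n+1$.
\item[(H2)] A linear system with coefficients of height at most $R$ has a solution space of height $\prec R$. A subspace of height at most $R$ has a basis with coordinates of height $\prec R$.
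\item[(H3)] (Liouville's inequality.) Fix a place $v$ and a polynomial $\Phi$ over $k'$, homogeneous of degree $e_i$ in the vector variable $y_i$. If the lines $k'y_i$ have height at most $R$ and $\Phi(y_1,\dots,y_j)\ne0$, then $|\Phi(y_1,\dots,y_j)|_v\ge e^{-CR}\prod\|y_i\|_v^{e_i}$.
\end{itemize}

The next lemma will let us treat all lines of small height at once.

\begin{lem}\label{FewSizes}
Let $\varphi$ be a linear form on $(k'_v)^n$, and put $\sigma(y)=\log(|\varphi(y)|_v/\|y\|_v)$. The finite values of $\sigma$ on lines of height at most $R$ lie in $n$ intervals of length $CR$, where $C$ does not depend on $\varphi$.
\end{lem}
\begin{proof}
Among the vectors spanning these finitely many lines, choose $y_1,y_2,\dots$ successively, so that $y_i$ minimizes $\sigma$ outside the span of $y_1,\dots,y_{i-1}$. The values $\sigma(y_i)$ are nondecreasing.

Let $y$ span one of the lines, and take the least $i$ such that $y=c_1y_1+\dots+c_iy_i$. Then $\sigma(y)\ge\sigma(y_i)$. Cramer's rule and (H3) give $|c_j|_v\|y_j\|_v\le e^{CR}\|y\|_v$ for each $j$. Hence $\sigma(y)\le\sigma(y_i)+CR$.
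\end{proof}

\subsection{Cartan and Gauss decompositions}
Choose a finite set $\Sigma$ of places of $k'$, containing the archimedean ones, such that the entries of $\Gamma$ are $\Sigma$-integers. Then $\Gamma$ is discrete in $G=\prod_{v\in\Sigma}\bG(k'_v)$. In a formula involving $|\cdot|_v$ or $\|\cdot\|_v$, an element of $G$ stands for its $v$-component.

Let $\mathbf T$ be a split maximal torus over $k'$, let $\Pi$ be a set of simple roots, and let $\mathbf U^\pm$ be the corresponding maximal unipotent subgroups. Put $T=\prod_{v\in\Sigma}\mathbf T(k'_v)$ and $r=\sharp\Pi\cdot\sharp\Sigma$. The homomorphism
$$
\log:T\to\mathbb R^r,\qquad \log a=(\log|\alpha(a)|_v)_{\alpha\in\Pi,\,v\in\Sigma},
$$
is proper. Inequalities in $\mathbb R^r$ are meant coordinatewise.

By the Cartan decomposition, there is a compact subgroup $K<G$ such that each $g\in G$ can be written as
$$
g=l'_g\,a_g\,l_g,\qquad l_g,l'_g\in K,\quad a_g\in T,\quad \log a_g\ge0.
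$$
We fix such an expression for each $g$. The vector $\kappa(g)=\log a_g$ changes by a bounded amount when $g$ is multiplied on either side by bounded elements \cite[Section 5]{Ben}. Also $\|\kappa(g)\|\prec|g|+1$ on $\Gamma$.

Multiplication identifies $\mathbf U^-\times\mathbf T\times\mathbf U^+$ with an open set $\{\Delta\ne0\}$, where $\Delta$ is a regular function on $\bG$ over $k'$. We write $u^-(h)$ for the first factor of a point $h$ of this set. Expressing $\mathbf U^\pm$ as ordered products of root groups gives one coordinate for each root $\beta$. The map $h\mapsto a^{-1}ha$, $a\in\mathbf T$, multiplies this coordinate by $\beta(a)^{-1}$ and fixes the $\mathbf T$-factor.

We fix a norm on each finite dimensional space of regular functions that occurs.

\begin{lem}[General position]\label{GenPos}
Given $D$ and $J$, there are a finite set $F\subset\Gamma$ and $c>0$ with the following property. Let $l,l'\in K$. For $1\le j\le J$, let $\phi_j$ be a regular function on $\bG$ of degree at most $D$ over $k'_{v_j}$, where $v_j\in\Sigma$. Then some $f\in F$ satisfies $|\phi_j(lfl')|_{v_j}\ge c\|\phi_j\|$ for all $j$.
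\end{lem}
\begin{proof}
After rescaling, we may assume that the data range over a compact set on which no $\phi_j$ is zero. Fix one choice of the data. Expand the coefficients of $h\mapsto\phi_j(lhl')$ in a basis of their $k'$-span. This shows that the zeros of the function in $\Gamma$ lie in a proper $k'$-subvariety. As $\bG$ is irreducible and $\Gamma$ is Zariski dense, some $f\in\Gamma$ avoids these $J$ subvarieties. The same $f$ works, with a uniform constant, for all nearby data. Compactness concludes the proof.
\end{proof}

\section{Convergence of Poincar\'e series}\label{Section3}

\subsection{Generic products}
The construction in this subsection is a variant of the generic product of Quint \cite{Quint}. It is used through the following observation.

\begin{lem}\label{Counting}
Let $F\subset\Gamma$ be finite and $X\subset\Gamma$. Suppose that $f(x,g)\in F$ can be chosen so that the map $(x,g)\mapsto xf(x,g)g$ is at most $M$-to-one on $X\times\Gamma$. Then $\PS_X(\delta)\le CM$, where $C$ depends only on $F$ and $S$.
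\end{lem}
\begin{proof}
Let $b=\max_{f\in F}|f|$. For $s>\delta$ we have $\PS_X(s)\PS_\Gamma(s)\le e^{sb}M\PS_\Gamma(s)<\infty$. Divide by $\PS_\Gamma(s)$ and let $s$ decrease to $\delta$.
\end{proof}

Fix a finite set $F\subset\Gamma$ and $\eta>0$. A triple $(x,f,g)\in\Gamma\times F\times\Gamma$ is \textit{aligned} if $|\Delta(l_xfl'_g)|_v\ge\eta$ for all $v\in\Sigma$. In this case $l_xfl'_g=u\,a\,u'$ with bounded Gauss factors. Put
\begin{equation}\label{Frame}
p=l'_x\,a_xua_x^{-1},\qquad\theta=u^{-1}l_x,\qquad\text{so that}\qquad x=p\,a_x\,\theta.
\end{equation}
Both $p$ and $\theta$ are bounded, because conjugation by $a_x$ does not increase the negative root coordinates. In the same way $a_g^{-1}u'a_g$ is bounded. The product $h=xfg$ equals $p\,(a_xa_g)\,a\,(a_g^{-1}u'a_g)\,l_g$. It follows that $\kappa(h)-\kappa(x)-\kappa(g)$ is bounded, and that
\begin{equation}\label{FrameH}
h=p\,a_h\,q\quad\text{with $q$ bounded}.
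\end{equation}
In particular, for a suitable constant $C_0$, the element $a_x$ belongs to
$$
\mathcal D(h)=\{b\in T:\ 0\le\log b\le\kappa(h)+C_0\}.
$$
When two triples are compared, the objects attached to the second one carry a tilde.

\begin{lem}\label{Classes}
The aligned triples with a given product $h$ fall into a bounded number of classes with the following properties.
\begin{enumerate}
\item For two triples in one class, $b^{-1}\tilde p^{-1}p\,b$ is bounded, uniformly for $b\in\mathcal D(h)$.
\item The number of triples for which $\kappa(x)$ lies in a given ball of radius $R\ge1$ is $\prec R^r$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(1).} Let $O\subset G$ consist of the elements whose root coordinates have absolute value at most $1$ and whose $T$-factor lies in a fixed compact neighborhood of the identity. Then $O$ is a compact neighborhood of the identity. Partition a compact set containing all the $p$ and $q$ into finitely many pieces $Y$ with $Y^{-1}Y\cup YY^{-1}\subset O$. Classify the triples by the pieces containing $p$ and $q$.

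For two triples in one class, put $z=\tilde p^{-1}p\in O$. By (\ref{FrameH}) we also have $a_h^{-1}za_h=\tilde qq^{-1}\in O$. Let $b\in\mathcal D(h)$. For a positive root $\beta$ we have $|\beta(b)|_v^{-1}\le1$. For a negative root we have $|\beta(b)|_v^{-1}\prec|\beta(a_h)|_v^{-1}$. So all coordinates of $b^{-1}zb$ are bounded.

\textbf{(2).} Within one class, (\ref{Frame}) gives
$$
\tilde x^{-1}x=\tilde\theta^{-1}\,(a_{\tilde x}^{-1}za_{\tilde x})\,(a_{\tilde x}^{-1}a_x)\,\theta.
$$
This is bounded when $\kappa(x)$ and $\kappa(\tilde x)$ lie in a common unit cube. Since $\Gamma$ is discrete, each cube allows boundedly many $x$. Finally, $g$ is determined by $x$, $f$ and $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConv} (1)]
Apply Lemma \ref{GenPos} to the function $\Delta$ at every place of $\Sigma$. We obtain $F$ and $\eta$ such that each pair $(x,g)$ extends to an aligned triple. For $|x|\le n$, the product map is at most $C(n+1)^r$-to-one by Lemma \ref{Classes} (2). Now use Lemma \ref{Counting}.
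\end{proof}

\subsection{Tame lines}
Let $E$ be a representation, with a basis of weight vectors of weights $\chi_1,\chi_2,\dots$. For $\alpha\in\Pi$, let $\mathfrak u_\alpha$ be the sum of the root spaces $\mathfrak g_\beta$ such that the coefficient of $\alpha$ in $\beta$ is negative. This is the nilradical of a parabolic subalgebra. Let $E_\alpha$ be the subspace of $E$ annihilated by $\mathfrak u_\alpha$. Since $E_\alpha$ is stable under a Borel subgroup, $Z_\alpha=\bG\cdot E_\alpha$ is a closed cone defined over $k'$.

\begin{defn}
A line of $E$ is \textit{tame} if it is contained in none of the cones $Z_\alpha$.
\end{defn}

\begin{lem}\label{ReductiveTame}
A line whose stabilizer is a proper reductive $k$-subgroup is tame.
\end{lem}
\begin{proof}
We work with complex Lie algebras. Let $\mathfrak m$ be that of the stabilizer. The Killing form of $\mathfrak g$ is nondegenerate on $\mathfrak m$, so $\mathfrak g=\mathfrak m\oplus\mathfrak m^\perp$ and $[\mathfrak m,\mathfrak m^\perp]\subset\mathfrak m^\perp$.

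If the line is not tame, then $\mathfrak m$ contains a conjugate $\mathfrak u$ of some $\mathfrak u_\alpha$. Now $\mathfrak m^\perp\subset\mathfrak u^\perp$, and $\mathfrak u^\perp$ is the parabolic subalgebra normalizing $\mathfrak u$. Thus $[\mathfrak u,\mathfrak m^\perp]\subset\mathfrak u\cap\mathfrak m^\perp=0$. Hence $\{Y\in\mathfrak m:[Y,\mathfrak m^\perp]=0\}$ is a nonzero proper ideal of $\mathfrak g$. It is defined over $k$, which contradicts our assumption on $\bG$.
\end{proof}

The next lemma marks the place where a path leaves the stabilizer of a tame line. It plays the part of the transition point at the exit of a quasiconvex set in \cite{Yang}.

\begin{lem}[Exit lemma]\label{Exit}
There are $F,\eta,C$, depending on $E$, with the following property. Let $x,g\in\Gamma$, and let $y$ span a tame line of height at most $R$, where $R\ge1$. Then there is $f\in F$ such that $(x,f,g)$ is aligned and, for each $(\alpha,v)\in\Pi\times\Sigma$, there are indices $i,j$ with $\chi_i-\chi_j=\alpha$ and
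\begin{equation}\label{BigCoord}
|(\theta y)_i|_v,\ |(\theta y)_j|_v\ \ge\ e^{-CR}\,\|\theta y\|_v.
\end{equation}
\end{lem}
\begin{proof}
Fix $(\alpha,v)$, and put $z=l_xy\in E(k'_v)$.

\textbf{Step 1.} Choose once and for all finitely many homogeneous polynomials defining $Z_\alpha$. One of them, $\Phi$, is nonzero at $y$. By (H3), $|\Phi(y)|_v\ge e^{-CR}\|y\|_v^{\deg\Phi}$. On the other hand, $\Phi$ vanishes on $l_x^{-1}E_\alpha(k'_v)$ and is Lipschitz on bounded sets. Therefore the distance from $z$ to $E_\alpha(k'_v)$ is at least $e^{-CR}\|y\|_v$. Consequently $\|X_\beta z\|_v\ge e^{-CR}\|y\|_v$ for one of the fixed root vectors $X_\beta$ spanning $\mathfrak u_\alpha$.

\textbf{Step 2.} The vector $X_\beta$ is a multiple of an iterated bracket of the $X_{-\alpha'}$, $\alpha'\in\Pi$, in which $X_{-\alpha}$ occurs. Expanding the bracket, we find a monomial $M$ in the $X_{-\alpha'}$, of bounded length and possibly empty, with $\|X_{-\alpha}Mz\|_v\ge e^{-CR}\|y\|_v$. Let $j$ be the index of a largest coordinate of $X_{-\alpha}Mz$. This coordinate is a fixed linear combination of the coordinates $(Mz)_i$ with $\chi_i=\chi_j+\alpha$. So for one such $i$,
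$$
|(Mz)_i|_v,\ |(X_{-\alpha}Mz)_j|_v\ \ge\ e^{-CR}\|y\|_v.
$$
These two numbers are derivatives at the identity of the functions $u\mapsto(uz)_i$ and $u\mapsto(uz)_j$ on $\mathbf U^-$. Hence both functions have norm at least $e^{-CR}\|y\|_v$ in the finite dimensional space spanned by the matrix coefficients of $\mathbf U^-$ on $E$.

\textbf{Step 3.} For a large fixed integer $e$, the rule $\psi\mapsto\Delta(\cdot)^e\psi(u^-(\cdot)^{-1})$ embeds that space linearly into the regular functions of bounded degree on $\bG$. Apply Lemma \ref{GenPos}, with $l=l_x$ and $l'=l'_g$, to the images of the $2r$ functions found above and to $\Delta$ at each place. The number and degrees of these functions do not depend on $R$, so neither do $F$ and $\eta$. Since $\Delta$ is bounded on $KFK$ and $\theta y=u^-(l_xfl'_g)^{-1}z$, we obtain (\ref{BigCoord}).
\end{proof}

\subsection{The convergence theorem}
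Let $\mathcal N_E(R)$ be the set of $x\in\Gamma$ for which there is a tame line $\ell\subset E$ such that $\ell$ and $x^{-1}\ell$ both have height at most $R$. There may be exponentially many such lines, but the bound below is polynomial in $R$.

\begin{prop}\label{Convergence}
For $R\ge1$ we have $\PS_{\mathcal N_E(R)}(\delta)\prec R^r$.
\end{prop}
\begin{proof}
For each $x\in\mathcal N_E(R)$, choose a vector $y_x$ spanning a line $\ell$ as in the definition. For $g\in\Gamma$, let $f(x,g)$ be given by Lemma \ref{Exit}, applied to $x$, $g$ and the vector $x^{-1}y_x$. By Lemma \ref{Counting}, it suffices to show that any $h\in\Gamma$ is the product of at most $CR^r$ of these triples.

\textbf{Step 1.} We refine the classes of Lemma \ref{Classes}. First, we require the indices $i,j$ attached to each $(\alpha,v)$ to be constant on a class. Next, let $p_0$ be the element $p$ of one triple of the class. Apply Lemma \ref{FewSizes} to each coordinate form $y\mapsto(p_0^{-1}y)_n$ at each place of $\Sigma$. We subdivide the class according to the intervals that contain the values at $y_x$, treating $-\infty$ as one more interval. The number of classes remains bounded, independently of $R$ and $h$.

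Take two triples in one refined class and fix $v$. For $b\in\mathcal D(h)$, put
$$
\psi(b)=\log\frac{\|b^{-1}p^{-1}y_x\|_v}{\|y_x\|_v},\qquad
\tilde\psi(b)=\log\frac{\|b^{-1}\tilde p^{-1}y_{\tilde x}\|_v}{\|y_{\tilde x}\|_v}.
$$
By Lemma \ref{Classes} (1), replacing $p$ or $\tilde p$ by $p_0$ changes these functions by a bounded amount. Since $b$ acts diagonally, the subdivision gives
\begin{equation}\label{SamePsi}
|\psi-\tilde\psi|\le CR\quad\text{on }\mathcal D(h).
\end{equation}

\textbf{Step 2.} Write $a=a_x$ and $\tilde a=a_{\tilde x}$. Fix $\alpha\in\Pi$, with indices $i,j$. By (\ref{Frame}) we have $a^{-1}p^{-1}y_x=\theta x^{-1}y_x$, which is the vector appearing in (\ref{BigCoord}). Apply $\tilde a^{-1}a$ to it and look at the $i$-th coordinate. This yields
$$
\psi(\tilde a)\ge\psi(a)+\log|\chi_i(\tilde a^{-1}a)|_v-CR.
$$
The second triple has the same index $i$, so we also have
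$$
\tilde\psi(a)\ge\tilde\psi(\tilde a)-\log|\chi_i(\tilde a^{-1}a)|_v-CR.
$$
Together with (\ref{SamePsi}), these inequalities show that
$$
\log|\chi_i(\tilde a^{-1}a)|_v=\psi(\tilde a)-\psi(a)+O(R).
$$
The same holds with $j$ in place of $i$. Subtracting, we get $\log|\alpha(\tilde a^{-1}a)|_v=O(R)$.

This is true for every $(\alpha,v)$. Thus, on each class, $\kappa(x)$ stays in a ball of radius $CR$. Lemma \ref{Classes} (2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConv} (2)]
By Chevalley's theorem, $\mathbf M$ is the stabilizer of a line $\ell$ in some representation $E$. The line is tame by Lemma \ref{ReductiveTame}. Hence $\Gamma\cap\mathbf M\subset\mathcal N_E(R)$ as soon as $R$ exceeds the height of $\ell$.
\end{proof}

\section{Heavy varieties}\label{Section4}

The goal of this section is the following weak form of the main theorem.

\begin{prop}\label{Superpoly}
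Assume the parabolic moment condition. For all $D$ and $t$, we have $w_n(V)\prec n^{-t}$ for $n\ge1$, uniformly over proper varieties $V$ of degree at most $D$.
\end{prop}

We use induction on $j=\dim V$, for all $D$ and $t$ simultaneously. Lowering the dimension by intersecting translates is an idea familiar from Larsen-Pink \cite{LP}. For $j=0$ we have $w_n(V)\le De^{-\delta n}$.

Let $0<j<\dim\bG$, and assume the result in smaller dimensions. It suffices to treat the family $\mathcal V$ of irreducible varieties of dimension $j$ and degree at most $D$. This family is invariant under translations.

\subsection{Stabilizers of heavy varieties}
For $V\in\mathcal V$, let $I(V)$ be the space of polynomials of degree at most $D$ that vanish on $V$. It determines $V$. So the group $\bH_V=\{h\in\bG:hV=V\}$ is the stabilizer of $I(V)$ under left translation, and its Lie algebra $\mathfrak h_V$ is the stabilizer of $I(V)$ in $\mathfrak g$. Note that
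\begin{equation}\label{Translate}
\mathfrak h_{Vg}=\mathfrak h_V,\qquad\mathfrak h_{g^{-1}V}=\Ad(g^{-1})\mathfrak h_V,\qquad\dim\bH_V\le j.
\end{equation}

Let $L$ be a large integer and put $s=\lceil L^{1/(2r)}\rceil$. Let $\varepsilon(L)$ be the supremum of $w_m(Y)$ over $s\le m\le2L$ and over varieties $Y$ with $\dim Y<j$ and $\deg Y\le D^2$. By the induction hypothesis, $\varepsilon(L)$ decays faster than any power of $L$.

\begin{defn}
A variety $V\in\mathcal V$ is \textit{$(m,t)$-heavy} if $w_m(V)\ge L^{-t}$.
\end{defn}

\begin{lem}\label{FewHeavy}
Fix $t>0$. For $L$ large and $s\le m\le2L$, the following hold.
\begin{enumerate}
\item The number of $(m,t)$-heavy varieties is $\prec L^{t+r}$.
\item Each of them is defined over $k$, and its algebra $\mathfrak h_V$ has height $\prec m$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(1).} Suppose there are $M=\lceil2w_m(\Gamma)L^t\rceil$ distinct heavy varieties. Their pairwise intersections have weight at most $\varepsilon(L)$, so
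$$
w_m(\Gamma)\ge ML^{-t}-M^2\varepsilon(L)\ge2w_m(\Gamma)-M^2\varepsilon(L).
$$
By Theorem \ref{ThmConv} (1) we have $M\prec L^{t+r}$ and $w_m(\Gamma)\ge1$. This is impossible for large $L$.

\textbf{(2).} A polynomial of degree at most $D$ which vanishes on $V\cap A(m)$ must vanish on $V$, for otherwise $w_m(V)\le\varepsilon(L)$. Thus $I(V)$ is defined by evaluation at boundedly many points of $A(m)$. It is therefore defined over $k$. By (H1) and (H2), first $I(V)$ and then $\mathfrak h_V$ have height $\prec m$.
\end{proof}

From now on we fix $t>0$, put $t'=t+2r+1$, and let $E$ be the exterior algebra of $\mathfrak g$.

\begin{lem}\label{HeavyInN}
There is $C_1$ such that, for $L$ large and $L\le m\le2L$, every $(m,t)$-heavy variety $V$ satisfies
$$
w_m\big(V\setminus\mathcal N_E(C_1s)\big)\prec L^{r-t'}.
$$
\end{lem}
\begin{proof}
Let $\ell\subset E$ be the top exterior power of $\mathfrak h_V$.

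\textbf{Step 1: heights.} Cut each $g\in V\cap A(m)$ in two ways, $g=xy=y'x'$, with $|y|=|y'|=s$. Call $g$ \textit{regular} if $x^{-1}V$ and $Vx'^{-1}$ are both $(s,t')$-heavy. Summing over $x$ and over $x'$ as in (\ref{Cut}), we see that the other elements have total weight at most
$$
2w_{m-s}(\Gamma)L^{-t'}\prec L^{r-t'}.
$$
If $g$ is regular, then (\ref{Translate}) gives
$$
\mathfrak h_V=\mathfrak h_{Vx'^{-1}},\qquad\Ad(g^{-1})\mathfrak h_V=\Ad(y^{-1})\mathfrak h_{x^{-1}V}.
$$
By Lemma \ref{FewHeavy} (2), both $\ell$ and $g^{-1}\ell$ have height at most $C_1s$. It remains to show that $\ell$ is tame.

\textbf{Step 2: a heavy coset.} The regular elements have weight at least $L^{-t}/2$. So the set of $x\in A(m-s)$ for which $x^{-1}V$ is $(s,t')$-heavy has weight $\succ L^{-t-r}$. By Lemma \ref{FewHeavy} (1), this set is covered by $\prec L^{t'+r}$ cosets $\bH_Vx$. Hence some $x\in\Gamma$ satisfies
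\begin{equation}\label{HeavyCoset}
w_{m-s}(\bH_Vx)\succ L^{-t-t'-2r}.
\end{equation}

\textbf{Step 3: tameness.} Finite subgroups of $\SL_N(k)$ have bounded order. So (\ref{HeavyCoset}) forces $\mathfrak h_V\ne0$ when $L$ is large. Also $\mathfrak h_V\ne\mathfrak g$, and $\mathfrak h_V$ is defined over $k$, so it is not an ideal. The stabilizer $\mathbf M$ of $\ell$ is therefore a proper $k$-subgroup containing $\bH_V$.

By the theorem of Borel-Tits \cite{BT}, a $k$-subgroup with nontrivial unipotent radical lies in a proper parabolic $k$-subgroup. If $\mathbf M$ were not reductive, $\bH_Vx$ would thus lie in a parabolic coset. Since $m-s\ge L/2$, the estimate (\ref{HeavyCoset}) would then contradict (\ref{Moment}) for large $L$. So $\mathbf M$ is reductive, and $\ell$ is tame by Lemma \ref{ReductiveTame}.
\end{proof}

\subsection{Proof of Proposition \ref{Superpoly}}
Let $\mathcal H_m$ be the union of the $(m,t)$-heavy varieties. Lemmas \ref{FewHeavy} and \ref{HeavyInN} and Proposition \ref{Convergence} give
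$$
\sum_{m=L}^{2L}w_m(\mathcal H_m)\ \prec\ \PS_{\mathcal N_E(C_1s)}(\delta)+L\cdot L^{t+r}\cdot L^{r-t'}\ \prec\ s^r+1\ \prec\ \sqrt L.
$$
For each large $L$ we can therefore choose $m\in[L,2L]$ with $w_m(\mathcal H_m)\le1/2$.

Given a large $n$, take $L=\lfloor\sqrt n\rfloor$ and this value of $m$. Write $n=Jm+m'$ with $0\le m'<m$. Let $V\in\mathcal V$, and cut each $g\in V\cap A(n)$ into $J$ blocks of length $m$ and a last block of length $m'$. The elements whose first $J$ blocks all lie in $\mathcal H_m$ have weight at most $2^{-J}w_{m'}(\Gamma)$.

Any other element is of the form $g=xyz$, where $y\notin\mathcal H_m$ is one of the $J$ blocks. The variety $x^{-1}Vz^{-1}$ contains $y$, so it is not $(m,t)$-heavy. Summing over the position of the block and over $x$ and $z$, we find
$$
w_n(V)\prec2^{-J}n^r+Jn^{2r}L^{-t}.
$$
Both $J$ and $L$ are comparable to $\sqrt n$, and $t$ is arbitrary. This completes the induction.\qed

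\section{Exponential decay on projective spaces}\label{Section5}

In this section we assume the parabolic moment condition, and $E$ is a nontrivial irreducible representation. It is absolutely irreducible because $\bG$ is split over $k'$. Norms of group elements are taken in $\operatorname{End}(E)$.

\begin{lem}\label{Expand}
Fix $c,t>0$ and $v\in\Sigma$. Uniformly over nonzero $y\in E(k')$,
$$
w_m\big(\{g\in\Gamma:\ \|g\|_v\ge e^{cm},\ \|gy\|_v\le\|y\|_v\}\big)\prec m^{-t}.
$$
\end{lem}
\begin{proof}
Cut each element of this set as $g=xz$, with $|z|=s=\lfloor\sqrt m\rfloor$. Fix an $x$ that occurs, and let $Z$ be the set of corresponding $z$. Let $\varphi$ be a row of $x$ of largest norm, so that $\|\varphi\|_v\ge e^{cm-Cs}$. The linear form $\Lambda(M)=\varphi(My)$ on $\operatorname{End}(E)$ has a coefficient of absolute value $\|\varphi\|_v\|y\|_v$. On $Z$ it satisfies $|\Lambda(z)|_v\le\|y\|_v$.

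Suppose that $Z$ contains a basis of $\operatorname{End}(E)$. Cramer's rule, (H1) and (H3) then bound all coefficients of $\Lambda$ by $e^{Cs}\|y\|_v$. This is false for large $m$. So $Z$ lies in a hyperplane of $\operatorname{End}(E)$. By Burnside's theorem, the hyperplane defines a proper subvariety of $\bG$, of bounded degree.

By Proposition \ref{Superpoly}, $w_s(Z)$ decays faster than any power of $m$, uniformly in $x$ and $y$. Summing over $x$ costs a factor $w_{m-s}(\Gamma)\prec m^r$.
\end{proof}

\begin{prop}\label{Lines}
The family of sets $\{g\in\Gamma:g\ell=\ell'\}$, where $\ell$ and $\ell'$ are lines of $E$, has a growth gap.
\end{prop}
\begin{proof}
Consider the nonnegative matrix
$$
M_n(\ell',\ell)=w_n(\{g:g\ell=\ell'\})
$$
as an operator on square summable functions on the set of lines. Its row and column sums equal $w_n(\Gamma)$. Cutting gives $M_{n+m}\le M_nM_m$ entrywise, so the operator norms are submultiplicative. It suffices to find one $m$ with $\|M_m\|<1$.

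The kernel of the action of $\Gamma$ on $E$ is finite, since its Zariski closure is a proper normal $k$-subgroup. The entries of $\Gamma$ on $E$ are $\Sigma$-integers up to a fixed denominator, and the determinant is $1$. By (H1), at most $e^{CR}$ elements satisfy $\min(\|g\|_v,\|g^{-1}\|_v)\le e^R$ at all $v\in\Sigma$. Fix $c>0$ small. Outside a set of exponentially small weight, each $g\in A(m)$ then has a place $v(g)\in\Sigma$ at which both $g$ and $g^{-1}$ have norm at least $e^{cm}$.

Write $M_m=M^0+M'+M''$. The term $M^0$ comes from the exceptional elements, and has exponentially small norm. Among the remaining pairs $(g,\ell)$, with $\ell=k'y$, those with $\|gy\|_{v(g)}\le\|y\|_{v(g)}$ contribute to $M'$, and the others to $M''$.

By Lemma \ref{Expand}, the column sums of $M'$ are $\prec m^{-r-2}$. Applying the lemma to $g^{-1}$ and to a vector spanning the target line, we get the same bound for the row sums of $M''$. Schur's test bounds the squared norm of a nonnegative matrix by the product of the suprema of its row sums and column sums. Hence $\|M'\|+\|M''\|\prec m^{-1}$, and $\|M_m\|\to0$.
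\end{proof}

\section{Sieving in spheres}\label{Section6}

Here we deduce Theorem \ref{ThmThin} from condition (3) of Theorem \ref{mainthm}. So $\bG$ is absolutely almost simple and simply connected. The proof combines the method of Bourgain-Gamburd \cite{BG}, a second moment sieve as in \cite{LM}, and the counting of prime divisors behind Gallagher's larger sieve \cite{Gal}.

\subsection{Finite quotients}
It is enough to consider $\Omega=\Gamma\cap\pi(Y(k))$ for a single cover $\pi$. Replacing $Y$ by the normalization of $\bG$ in $k(Y)$ changes $\Omega$ only inside a proper subvariety. We may thus assume that $\pi$ is finite. Then the points of $Y(k)$ above $\Gamma$ are integral outside a fixed finite set of primes.

For a large prime $p$ that splits completely in $k'$, choose a prime of $k$ above $p$. This gives a reduction map $\Gamma\to G_p:=\bG(\mathbb F_p)$. By \cite[Theorem 3.6.2]{Serre}, there are $\eta>0$ and a number field $k''\supset k'$ with the following property. For all large $p$ that split completely in $k''$, the image $\Omega_p$ of $\Omega$ satisfies
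\begin{equation}\label{Density}
\sharp\Omega_p\le(1-\eta)\,\sharp G_p.
\end{equation}
Only such primes are used below. We need three more published results.

\begin{itemize}
\item[(F1)] \cite{Nori,LP} There is $D_0$ such that, for large $p$, every coset of a proper subgroup of $G_p$ lies in the zero set of a polynomial of degree at most $D_0$ which does not vanish identically on the reduction of $\bG$.
\item[(F2)] \cite{BGT,PSz} For $M\ge2$, an $M$-approximate subgroup generating $G_p$ has size at most $M^C$ or at least $M^{-C}\sharp G_p$.
\item[(F3)] \cite[Section 1.4]{Tao} Let $\mu$ be a symmetric probability measure on a finite group, and let $M\ge2$. If $\|\mu*\mu\|_2>M^{-1}\|\mu\|_2$, then there are an $M^C$-approximate subgroup $B$ and an element $x$ with $M^{-C}\le\|\mu\|_2^2\,\sharp B\le M^C$ and $\mu(xB)\ge M^{-C}$.
\end{itemize}

Call a probability measure on $G_p$ \textit{$\tau$-spread} if every coset of a proper subgroup has mass at most $p^{-\tau}$. The next lemma is the argument of Bourgain-Gamburd.

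\begin{lem}\label{Flatten}
For each $\tau>0$ there is $J$ such that, for large $p$, any convolution of $J$ $\tau$-spread measures is within $1/p$ of the uniform measure in the $\ell^1$-norm.
\end{lem}
\begin{proof}
Let $\nu$ be $\tau$-spread, and let $\check\nu$ be its reflection. Any convolution power $\mu$ of $\check\nu*\nu$ is symmetric and $\tau$-spread. In particular $\|\mu\|_2^2\le p^{-\tau}$.

Suppose that $\|\mu\|_2^2\ge p^{1/2}/\sharp G_p$, and take $M=p^c$ with $c$ small in terms of $\tau$. An approximate subgroup as in (F3) would generate $G_p$, because $\mu$ is spread, and its size would contradict (F2). Thus $\|\mu*\mu\|_2\le p^{-c}\|\mu\|_2$. It follows that $\|(\check\nu*\nu)^{*i}\|_2^2\le p^{1/2}/\sharp G_p$ for some bounded $i$.

Let $\rho$ be the norm of convolution by $\nu$ on functions of mean zero. Nontrivial representations of $G_p$ have dimension at least $(p-1)/2$, since $G_p$ is generated by images of $\SL_2(\mathbb F_p)$. Taking the trace in the regular representation gives $\frac{p-1}2\rho^{4i}\le p^{1/2}$. Hence $\rho\le p^{-c'}$, with $c'>0$ depending on $\tau$. The distance in the statement is at most $(\sharp G_p)^{1/2}p^{-c'J}$.
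\end{proof}

\subsection{Reduction of large sets}
Let $\phi_1,\dots,\phi_h$ be monomials that form a basis of the regular functions of degree at most $D_0$ on $\bG$. Let $\epsilon$ be the growth gap for varieties of degree at most $D_0\deg\bG$. For large $m$, define $Q$ by
$$
Q^{N^2+1}=e^{\epsilon m/2},
$$
and let $\mathcal Q$ be the set of our primes in $[Q,2Q]$. By Chebotarev's theorem, $\sharp\mathcal Q\succ Q/\log Q$.

Put $\tau=1/(4h)$. A set $X\subset A(m)$ is \textit{large} if $w_m(X)\ge e^{-\epsilon m/2}$. A prime $q$ is \textit{good} for $X$ if the uniform measure on $X$ reduces to a $\tau$-spread measure on $G_q$.

\begin{lem}\label{GoodPrimes}
For $m$ sufficiently large and any large set $X$, the proportion of primes of $\mathcal Q$ that are not good for $X$ is at most $Q^{-1/3}$.
\end{lem}
\begin{proof}
Choose $x_1,\dots,x_h$ independently and uniformly in $X$, and put $\Phi=\det(\phi_i(x_j))$. The zero set of a nonzero combination of the $\phi_i$ contains a proportion $\prec e^{-\epsilon m/2}$ of $X$. Revealing the columns one at a time, we get $\Pr(\Phi=0)\prec e^{-\epsilon m/2}$.

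A nonzero value of $\Phi$ has height $\prec m$, so it vanishes modulo at most $Cm$ primes. The average over $q\in\mathcal Q$ of $\Pr(\Phi\equiv0\bmod q)$ is therefore at most $Q^{-2/3}$ for large $m$.

If $q$ is not good, then all the $x_j$ reduce into one coset of a proper subgroup with probability at least $q^{-1/4}\ge Q^{-1/3}$. By (F1), $\Phi\equiv0\bmod q$ on this event. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmThin}]
Take $J$ from Lemma \ref{Flatten}, and write $n=Jm+m'$ with $0\le m'<J$. Fix $z\in A(m')$, and let $g=x_1\cdots x_Jz$, where the $x_i$ are independent and uniform in $A(m)$. For $p\in\mathcal Q$, put
$$
\xi_p=\mathbf 1_{\Omega_p}(g\bmod p)-\sharp\Omega_p/\sharp G_p.
$$

Fix $p$, and condition on the residues of the $x_i$ modulo $p$. This determines $\xi_p$. The $x_i$ remain independent, and each is uniform on a residue class $X_i\subset A(m)$. There are at most $(2Q)^{N^2}$ classes, and $w_m(\Gamma)\ge1$. So all the $X_i$ are large, outside an event of probability $\prec Q^{-1}$.

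When they are large, Lemma \ref{GoodPrimes} shows that all but a proportion $JQ^{-1/3}$ of the primes $q\in\mathcal Q$ are good for every $X_i$. For these $q$, the conditional expectation of $\xi_q$ has absolute value at most $1/Q$, by Lemma \ref{Flatten}. Averaging over $q$ and then over $p$, we obtain
$$
\mathbb E\Big[\Big(\frac1{\sharp\mathcal Q}\sum_{p\in\mathcal Q}\xi_p\Big)^2\Big]\prec Q^{-1/3}.
$$
If $g\in\Omega$, then $\xi_p\ge\eta$ for all $p$, by (\ref{Density}). Hence $\Pr(g\in\Omega)\prec Q^{-1/3}$. Every element of $A(n)$ is a product of the above form, and there are boundedly many $z$. We conclude that
$$
w_n(\Omega)\prec w_m(\Gamma)^JQ^{-1/3}\prec n^{rJ}Q^{-1/3},
$$
which is exponentially small in $n$.
\end{proof}

\section{Proof of Main Theorem}\label{Section7}

Parabolic subgroups form finitely many conjugacy classes over $\mathbb C$, so parabolic cosets have bounded degree. This gives $(3)\Rightarrow(2)$. The implication $(2)\Rightarrow(1)$ follows by summation over spheres. An anisotropic group has no proper parabolic $k$-subgroup, so it satisfies (1). Only one implication remains.

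\subsection{Direction $(1)\Rightarrow(3)$}
We use induction on the dimension $j$ once more, the case $j=0$ being clear. Let $\mathcal V$ and $I(V)$ be as in Section \ref{Section4}.

Decompose the exterior algebra of the space of polynomials of degree at most $D$ into irreducible representations. Let $V'\in\mathcal V$ be defined over $k$. The top exterior power of $I(V')$ is not fixed by $\bG$, because $V'\ne\bG$. It therefore projects onto a line in some nontrivial summand. Proposition \ref{Lines}, applied to the finitely many summands, gives $\epsilon>0$ such that
\begin{equation}\label{Transport}
w_n(\{x\in\Gamma:xV'=V\})\prec e^{-\epsilon n}
\end{equation}
for all such $V'$ and all $V\in\mathcal V$. After decreasing $\epsilon$, the induction hypothesis also gives $w_n(Y)\prec e^{-\epsilon n}$ whenever $\dim Y<j$ and $\deg Y\le D^2$.

Let $n$ be large, put $m=\lfloor n/2\rfloor$, and let $\mathcal W$ be the set of $V'\in\mathcal V$ with $w_m(V')\ge e^{-\epsilon m/3}$. We repeat the proof of Lemma \ref{FewHeavy} with $M=\lceil2w_m(\Gamma)e^{\epsilon m/3}\rceil$. Since $M^2e^{-\epsilon m}\to0$, it shows that $\sharp\mathcal W\prec m^re^{\epsilon m/3}$ and that the members of $\mathcal W$ are defined over $k$.

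For $V\in\mathcal V$, inequality (\ref{Cut}) gives
$$
w_n(V)\le e^{-\delta(n-m)}\sum_{x\in A(n-m)}w_m(x^{-1}V).
$$
The terms with $x^{-1}V\notin\mathcal W$ contribute at most $w_{n-m}(\Gamma)e^{-\epsilon m/3}$. By (\ref{Transport}), the other terms contribute $\prec\sharp\mathcal W\cdot e^{-\epsilon m}w_m(\Gamma)$. Altogether $w_n(V)\prec n^{2r}e^{-\epsilon m/3}$. So $\mathcal V$ has a growth gap, and Theorem \ref{mainthm} is proved.\qed

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{CorLattice}]
In the lattice case, we use Margulis' arithmeticity theorem, Borel's theorems on density and commensurators, and the compactness criterion; see \cite{Mar}. They provide an adjoint, $\mathbb Q$-simple, $\mathbb Q$-anisotropic group $\bG$ and an algebraic projection $\bG(\mathbb R)^0\to H$. This projection maps a Zariski dense subgroup of $\bG(\mathbb Q)$ isomorphically onto $\Gamma$. In the compact case, $H=\bG(\mathbb R)$ and $\Gamma\subset\bG(k)$ for a real number field $k$, and compactness makes $\bG$ anisotropic over $k$.

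In both cases Theorem \ref{mainthm} gives (1). Assertion (2) follows, because the regular semisimple elements form a nonempty Zariski open set.

In characteristic zero, the pairs generating a Zariski dense subgroup of a semisimple group form a nonempty Zariski open subset of $\bG\times\bG$ \cite[Section 4]{BGGT}. Let $\Phi$ be a nonzero regular function vanishing on the complement. For $g$ outside a proper subvariety, $\Phi(g,\cdot)$ is a nonzero function of bounded degree. Two applications of Theorem \ref{mainthm} (3) now give (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorGalois}]
The group $\bG=\SL_1(\mathcal A)$ is an anisotropic form of $\SL_d$. Its generic reduced characteristic polynomial has Galois group $\mathfrak S_d$ over $\mathbb C(\bG)$, hence over $k(\bG)$. Specialization preserves the Galois group outside a thin set \cite[Section 3.3]{Serre}, so Theorem \ref{ThmThin} applies.
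\end{proof}

\begin{thebibliography}{99}

\bibitem{Aoun} R. Aoun, \emph{Transience of algebraic varieties in linear groups -- applications to generic Zariski density}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem{Ben} Y. Benoist, \emph{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. \textbf{144} (1996).

\bibitem{BoGu} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BT} A. Borel and J. Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I}, Invent. Math. \textbf{12} (1971).

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\mathbb F_p)$}, Ann. of Math. \textbf{167} (2008).

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. \textbf{179} (2010).

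\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Strongly dense free subgroups of semisimple algebraic groups}, Israel J. Math. \textbf{192} (2012).

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem{Choi} I. Choi, \emph{Acylindrically hyperbolic groups and counting problems}, arXiv:2504.20985.

\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. \textbf{118} (2000).

\bibitem{DY} L. Ding and W. Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{Gal} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971).

\bibitem{GTT} I. Gekhtman, S. Taylor and G. Tiozzo, \emph{Counting loxodromics for hyperbolic actions}, J. Topol. \textbf{11} (2018).

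\bibitem{GN} A. Gorodnik and A. Nevo, \emph{Splitting fields of elements in arithmetic groups}, Math. Res. Lett. \textbf{18} (2011).

\bibitem{Heintz} J. Heintz, \emph{Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. \textbf{24} (1983).

\bibitem{JKZ} F. Jouve, E. Kowalski and D. Zywina, \emph{Splitting fields of characteristic polynomials of random elements in arithmetic groups}, Israel J. Math. \textbf{193} (2013).

\bibitem{Kow} E. Kowalski, \emph{Sieve in discrete groups, especially sparse}, in: Thin groups and superstrong approximation, MSRI Publ. \textbf{61}, 2014.

\bibitem{LP} M. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{LM} A. Lubotzky and C. Meiri, \emph{Sieve methods in group theory I: Powers in linear groups}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

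\bibitem{Nori} M. V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. \textbf{88} (1987).

\bibitem{PSz} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{Quint} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. \textbf{77} (2002).

\bibitem{Riv} I. Rivin, \emph{Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms}, Duke Math. J. \textbf{142} (2008).

\bibitem{Serre} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.

\bibitem{Tao} T. Tao, \emph{Expansion in finite simple groups of Lie type}, Grad. Stud. Math. \textbf{164}, Amer. Math. Soc., 2015.

\bibitem{Yang} W. Yang, \emph{Purely exponential growth of cusp-uniform actions}, Ergodic Theory Dynam. Systems \textbf{39} (2019); arXiv:1602.07897.

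\bibitem{YangGen} W. Yang, \emph{Genericity of contracting elements in groups}, Math. Ann. \textbf{376} (2020).

\end{thebibliography}

\end{document}
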